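\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newtheorem*{assumption}{Assumption}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddc}{dd^c}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Plurisubharmonic functions on Galois covers]{Plurisubharmonic functions on Galois covers\\ and non-abelian generic vanishing}
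\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every infinite Galois cover of a compact K\"ahler manifold carries a non-constant plurisubharmonic function. No linear representation of the deck group is needed. The function can be taken bounded if the group has exponential growth, and also in $L^q$ if the group is acylindrically hyperbolic. For the latter groups we deduce a generic vanishing theorem, Koll\'ar's inequality $\chi(X,K_X)\geq 0$ when the cover is Stein, and the strict inequality for aspherical manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper extends to non-abelian covering spaces some of the convexity on which generic vanishing depends. Liu, Maxim and Wang \cite{LMW} control the homology of infinite cyclic covers by a generic vanishing theorem on semi-abelian varieties. Through the work of Bhatt, Schnell and Scholze \cite{BSS}, that theorem rests on the fact that the universal cover of an abelian variety is Stein. For a general deck group two questions arise: does the cover have any convexity at all, and does convexity force vanishing?

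Let $X$ be a compact connected K\"ahler manifold of dimension $n\geq 1$, and let $M\to X$ be a connected Galois cover with group $\Gamma$. We give $M$ the pulled back K\"ahler form $\omega$, and we abbreviate plurisubharmonic to \emph{psh}. Our main result answers the first question for all groups.

\begin{theorem}\label{main}
Assume that $\Gamma$ is infinite.
\begin{enumerate}
\item There is a non-constant psh function $\psi$ on $M$ of at most linear growth, i.e., $\psi\leq C(1+\operatorname{dist}(\cdot,x_0))$.
\item If $\Gamma$ has exponential growth, there is a non-constant bounded psh function on $M$.
\item If $\Gamma$ is acylindrically hyperbolic, there is a psh function $h$ on $M$ with $-1\leq h<0$ and $h\in L^q(M)$ for all $q>2n$.
\end{enumerate}
\end{theorem}

Shafarevich asked whether the universal cover of a projective manifold is holomorphically convex. This holds for linear fundamental groups \cite{Ey,EKPR}, but counterexamples have recently appeared \cite{OA1,OA2}. Earlier constructions of psh functions on covers start from some additional structure: a linear representation, an isometric action on a Hilbert space without fixed point \cite{Mo,KS}, several ends \cite{NR}, or a metric of non-positive curvature. For curves, part (2) follows from Varopoulos' theorem on transience \cite{VSC}. For $n\geq 2$ and a general group, we know of no earlier construction of a non-constant psh function, even on the universal cover.

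Acylindrically hyperbolic groups include non-elementary hyperbolic and relatively hyperbolic groups, most mapping class groups, and $\mathrm{Out}(F_k)$ for $k\geq 2$; see \cite{Os}. They need not be linear or residually finite.

Our first application concerns the second question. Write $\Omega^p_{(2)}(M)$ for the space of square integrable holomorphic $p$-forms. If $\Gamma$ is free abelian, this space vanishes exactly when $H^0(X,\Omega_X^p\otimes L)=0$ for the flat line bundle $L$ of a generic unitary character of $\Gamma$. So the following is a non-abelian analogue of the theorem of Green and Lazarsfeld \cite{GL}, with $r$ in the role of the Albanese dimension.

\begin{theorem}\label{gv}
Let $\Gamma$ be acylindrically hyperbolic. Suppose that $M$ carries a smooth, $d$-exact, semipositive $(1,1)$-form $\eta$ which has rank $r$ at some point. Then
$$\Omega^p_{(2)}(M)=0\quad\text{for all } p<r.$$
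If $r=n$, then $\chi(X,K_X)=\dim_\Gamma\Omega^n_{(2)}(M)\geq 0$.
\end{theorem}

\begin{rmk}
No growth or equivariance is asked of $\eta$ or of its primitive. One may take $\eta=\sum i\,df_j\wedge d\bar f_j$ for any holomorphic functions with $df_1\wedge\dots\wedge df_r\not\equiv 0$. In particular, $\chi(X,K_X)\geq0$ if $M$ is Stein. By contrast, the vanishing theorem of Gromov \cite{Gr} needs a bounded primitive of $\omega$, and those of Jost--Zuo \cite{JZ} and Cao--Xavier \cite{CX} need a primitive of linear growth.
\end{rmk}

The second application is a non-vanishing theorem, which fails for abelian covers.

\begin{theorem}\label{nv}
Let $\Gamma$ be acylindrically hyperbolic.
\begin{enumerate}
\item If $M$ carries a non-zero bounded holomorphic $n$-form, for instance if $H^0(X,K_X)\neq0$, then $\Omega^n_{(2)}(M)\neq 0$.
\item If some K\"ahler class lies in the image of $H^2(\Gamma,\bR)\to H^2(X,\bR)$, then $\chi(X,K_X)>0$.
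\end{enumerate}
In particular, a compact aspherical K\"ahler manifold with acylindrically hyperbolic fundamental group has $\chi(X,K_X)>0$, and its middle $L^2$-Betti number is positive.
\end{theorem}

For word hyperbolic groups, the last statement is due to Gromov \cite{Gr}.

\begin{rmk}
Koll\'ar \cite[Conjecture 18.12.1]{Ko} conjectured that $\chi(X,K_X)\geq0$ whenever $X$ is projective with generically large fundamental group. Deng and Wang \cite{DW} proved this for linear groups. We do not prove the whole conjecture, even for acylindrically hyperbolic groups. What we show for these groups, with no further hypothesis, is that a non-zero $L^2$ holomorphic form of degree $p<n$ produces non-zero closed positive currents with compact support in $M$ (Proposition \ref{cpt}). The conjecture calls for compact subvarieties instead. We also do not know whether Theorem \ref{main}(2) extends to groups of intermediate growth.
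\end{rmk}

Vanishing on $M$ has the usual consequence for finite covers.

\begin{cor}\label{tower}
In the situation of Theorem \ref{gv}, let $\Gamma_j$ be a decreasing sequence of normal subgroups of finite index with trivial intersection, and put $X_j=M/\Gamma_j$. Then $h^{p,0}(X_j)/[\Gamma:\Gamma_j]\to 0$ for $p<r$. If $r=n$, then $h^{n,0}(X_j)/[\Gamma:\Gamma_j]\to\chi(X,K_X)$.
\end{cor}

Here is the plan. Section \ref{pre} collects standard analytic facts. In Section \ref{ma} we solve a Monge--Amp\`ere equation to obtain an $\omega$-psh function with a well of depth $t$ and of volume $O(t^n)$. Rescaling these functions proves Theorem \ref{main}(1). In Section \ref{growth} we show that such a well must be steep if $\Gamma$ grows quickly, which gives parts (2) and (3). Theorems \ref{gv} and \ref{nv} and Corollary \ref{tower} are proved in Section \ref{apl}, and Section \ref{exe} contains examples.

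\section{Analytic Preliminaries}\label{pre}

We write $\ddc=i\partial\db$ and $\omega_\vp=\omega+\ddc\vp$. Functions are integrated against $\omega^n$ unless another volume form is shown. A function $\vp\not\equiv-\infty$ is \emph{$\eps\omega$-psh} if it is locally the sum of a psh function and a smooth function, and $\ddc\vp\geq-\eps\omega$.

Fix a connected, relatively compact open set $B\subset M$ with smooth boundary, whose translates cover $M$. The set $\Sigma=\{s\in\Gamma\mid sB\cap B\neq\emptyset\}$ is finite and generates $\Gamma$, and each point of $M$ lies in $\gamma B$ for at most $|\Sigma|$ elements $\gamma$. Put
$$m_\vp(\gamma)=\int_{\gamma B}|\vp|,\qquad\text{so that}\qquad m_{\vp\circ\gamma}(s)=m_\vp(\gamma s).$$
Partial sums of a $\Gamma$-invariant partition of unity give functions $\rho_R\in C_c^\infty(M)$, $0\leq\rho_R\leq 1$, which equal $1$ on any given compact set for large $R$, and for which $|d\rho_R|$ and $|\ddc\rho_R|$ are bounded independently of $R$.

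The following compactness statement is obtained from \cite[Theorems 3.2.12, 3.2.13 and 4.1.8]{Ho} by adding local potentials of $\eps_j\omega$.

\begin{lemma}\label{compact}
Let $\psi_j$ be $\eps_j\omega$-psh functions on $M$, with $0\leq \eps_j\to0$. Assume either that $(\psi_j)$ is bounded in $L^1_{\rm loc}$, or that $\psi_j\leq0$ and $m_{\psi_j}(1)$ is bounded. Then a subsequence converges to a psh function $\psi$ in $L^q_{\rm loc}$ for every $q<\infty$. Along this subsequence, $d\psi_j\to d\psi$ in $L^1_{\rm loc}$, and $\limsup_j\sup_L\psi_j\leq\sup_L\psi$ for every compact set $L$.
\end{lemma}

\begin{lemma}\label{harnack}
For each compact $L\subset M$ and $1\leq q<\infty$ there is $C>0$ such that every psh function $\psi\leq 0$ on $M$ satisfies
$$\|\psi\|_{L^q(L)}\leq C\,m_\psi(1)\qquad\text{and}\qquad \sup_L\psi\leq-C^{-1}m_\psi(1).$$
\end{lemma}

\begin{proof}
Normalize $m_\psi(1)=1$. The first inequality follows from Lemma \ref{compact}. If the second failed, that lemma would give a psh function $\psi\leq0$ with $m_\psi(1)=1$ and $\sup_L\psi=0$, against the maximum principle.
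\end{proof}

Since $M$ covers a compact manifold, it is complete and has bounded geometry. Hence the next two results apply.
\begin{itemize}
\item[(O)] \emph{Omori's maximum principle} \cite{Om}: if $v\in C^2(M)$ is bounded above, there are points $x_j$ with $v(x_j)\to\sup v$ and $\ddc v\leq\omega/j$ at $x_j$.
\item[(CY)] \emph{The theorem of Cheng and Yau} \cite[Theorem 4.4]{CY}: for real $f\in C_c^\infty(M)$ there is a smooth bounded function $\vp$, with bounded gradient, such that $\omega_\vp$ is a K\"ahler form uniformly equivalent to $\omega$ and $\omega_\vp^n=e^{\vp+f}\omega^n$.
\end{itemize}

\section{A Monge--Amp\`ere equation and functions of linear growth}\label{ma}

Fix $\zeta\in C_c^\infty(M)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B$, and let $Q=\supp\zeta$. For $t\geq1$, let $\vp_t$ be the solution given by (CY) of
\begin{equation}\label{MA}
(\omega+\ddc\vp_t)^n=e^{\vp_t+t\zeta}\,\omega^n .
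\end{equation}
The idea of concentrating Monge--Amp\`ere mass in order to dig a well in the potential comes from Demailly \cite{De1}.

\begin{prop}\label{well}
There is a constant $C$, independent of $t$, such that:
\begin{enumerate}
\item $-t\leq\vp_t\leq0$;
\item $\vp_t$ is integrable and tends to $0$ at infinity;
\item $\displaystyle\int_M(1-e^{\vp_t})\leq\int_Qe^{\vp_t+t\zeta}\leq Ct^n$;
\item the mean value of $\vp_t+t$ on $B$ is at most $n\log t+C$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\vp=\vp_t$.

(1) At the points given by (O) for $\vp$, equation \eqref{MA} shows that $\vp+t\zeta\leq o(1)$. At the points given by (O) for $-\vp$, it shows that $\vp+t\zeta\geq o(1)$.

(2) Let $\Delta=\tr_{\omega_\vp}\ddc$, which is a positive multiple of the Laplace--Beltrami operator of $\omega_\vp$. Put $v=-\vp\geq0$. The inequality of arithmetic and geometric means gives
$$\Delta v=\tr_{\omega_\vp}\omega-n\geq n\big(e^{(v-t\zeta)/n}-1\big)\geq v-t\zeta .$$
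Exhaust $M$ by relatively compact smooth domains $U_j$, and solve $w_j-\Delta w_j=t\zeta$ on $U_j$ with zero boundary values. By the maximum principle, $0\leq w_j\leq t$ and $w_j$ increases with $j$. The outer normal derivative of $w_j$ is non-positive, so Green's formula gives $\int_{U_j} w_j\,\omega_\vp^n\leq t\int_M\zeta\,\omega_\vp^n$. Thus $w=\lim w_j$ is a bounded, integrable, smooth solution of $w-\Delta w=t\zeta$.

Now $\Delta(v-w)\geq v-w$. Since $\omega_\vp$ is uniformly equivalent to $\omega$, (O) implies that $v\leq w$. So $\vp$ is integrable. As its gradient is bounded, it tends to $0$ at infinity.

(3) The form $\Theta=\sum_{k=0}^{n-1}\omega_\vp^k\wedge\omega^{n-1-k}$ is closed and bounded, and
$$\int_M\rho_R\,(\omega_\vp^n-\omega^n)=\int_M\rho_R\,\ddc\vp\wedge\Theta=\int_M\vp\,\ddc\rho_R\wedge\Theta .$$
Let $R\to\infty$. By (2) and dominated convergence, $\int_M(e^{\vp+t\zeta}-1)=0$. Therefore
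$$\int_M(1-e^\vp)=\int_Q(e^{\vp+t\zeta}-e^\vp)\leq\int_Qe^{\vp+t\zeta}=\int_Q\omega_\vp^n .$$
We have $\omega_\vp\leq t\,\omega_{\vp/t}$ and $-1\leq\vp/t\leq0$. So the last integral is at most $Ct^n$, by the Chern--Levine--Nirenberg inequality \cite[III.3.3]{De2}.

(4) By (3), $\int_Be^{\vp+t}\leq Ct^n$. Apply Jensen's inequality.
\end{proof}

We next rescale $\vp_t$ where it is steepest, in the manner of Brody \cite{Br} and of the construction of harmonic cocycles in \cite{Mo,KS}.

\begin{theorem}\label{linear}
If $\Gamma$ is infinite, there is a non-constant psh function $\psi$ on $M$ with $\int_{\gamma B}|d\psi|\leq1$ for all $\gamma\in\Gamma$.
\end{theorem}

\begin{proof}
Put $A_t=\sup_\gamma\int_{\gamma B}|d\vp_t|$, which is finite for each $t$. We claim that $A_t$ is unbounded.

Suppose it is bounded, and let $c_t$ be the mean value of $\vp_t$ on $B$. By the Poincar\'e inequality, the family $\vp_t-c_t$ is bounded in $L^1_{\rm loc}$. These functions are $\omega$-psh, so they are uniformly bounded above on compact sets. By \eqref{MA} and the inequality of arithmetic and geometric means,
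$$\int_Be^{(\vp_t+t)/n}\leq\int_M\zeta\,\omega_{\vp_t}\wedge\omega^{n-1}=\int_M\zeta\,\omega^n+\int_M(\vp_t-c_t)\,\ddc\zeta\wedge\omega^{n-1}\leq C.$$
Jensen's inequality shows that $c_t+t$ is bounded above. Hence $\vp_t\leq-t+C_L$ on every compact set $L$. Taking $L=Q$ in Proposition \ref{well}(3), we see that $\int_M(1-e^{\vp_t})$ is bounded. But the integrand is non-negative and tends to $1$ pointwise. By Fatou's lemma $M$ has finite volume, which is false. This proves the claim.

Choose $t_j$ with $A_{t_j}\to\infty$, and $\gamma_j$ with $\int_{\gamma_jB}|d\vp_{t_j}|\geq A_{t_j}/2$. Let $\psi_j$ be $(\vp_{t_j}\circ\gamma_j)/A_{t_j}$ minus its mean value on $B$. Then $\psi_j$ is $A_{t_j}^{-1}\omega$-psh, and
$$\int_B|d\psi_j|\geq\frac12,\qquad\int_{\gamma B}|d\psi_j|\leq1\quad\text{for all }\gamma.$$
By the Poincar\'e inequality, $(\psi_j)$ is bounded in $L^1_{\rm loc}$. Lemma \ref{compact} gives a psh limit $\psi$, and both inequalities pass to the limit.
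\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $\psi$ be as in Theorem \ref{linear}. By the Poincar\'e inequality, the mean values of $\psi$ on $\gamma B$ and on $\gamma sB$ differ by a bounded amount, for $\gamma\in\Gamma$ and $s\in\Sigma$. Using also the sub-mean value inequality, $\sup_{\gamma B}\psi$ exceeds the mean value on $\gamma B$ by a bounded amount. So $\sup_{\gamma B}\psi$ grows at most linearly in the word length of $\gamma$, and the word metric is quasi-isometric to the metric of $M$.
\end{proof}

\section{Bounded plurisubharmonic functions and growth of groups}\label{growth}

For a non-empty finite set $S\subset\Gamma$, let $S^N$ be the set of products of $N$ elements of $S$, and let $\lambda(S)=\lim_N|S^N|^{1/N}$. We compare this growth rate with the decay of negative psh functions.

\begin{defn}
The \emph{Harnack function} of the cover is
$$a(\gamma)=\inf\{m_\psi(\gamma)\mid\psi\leq0\text{ psh on }M,\ m_\psi(1)=1\}.$$
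\end{defn}

Constant functions show that $a(\gamma)\leq1$. Lemma \ref{harnack}, applied to $\psi\circ\gamma$, shows that $a(\gamma)>0$. The following inequality is the key to the rest of the paper.

\begin{theorem}\label{entropy}
For every non-empty finite set $S\subset\Gamma$,
$$\min_{s\in S}a(s)\leq\lambda(S)^{-1/n}.$$
\end{theorem}

\begin{proof}
Fix $b$ with $0<b<\min_Sa$; in particular $b<1$. We claim that there is $m_0>0$ such that every $\omega$-psh function $\vp\leq0$ and every $\gamma$ with $m_\vp(\gamma)\geq m_0$ satisfy
\begin{equation}\label{step}
\sup_{\gamma B}\vp\leq-1\qquad\text{and}\qquad m_\vp(\gamma s)\geq b\,m_\vp(\gamma)\quad\text{for all }s\in S.
\end{equation}
Replacing $\vp$ by $\vp\circ\gamma$, we may take $\gamma=1$. Suppose that \eqref{step} fails for a sequence of such functions $v_j$ with $m_{v_j}(1)\to\infty$. By Lemma \ref{compact}, a subsequence of $v_j/m_{v_j}(1)$ converges to a psh function $\psi\leq0$ with $m_\psi(1)=1$. Then $\sup_{\bar B}\psi<0$, and $m_\psi(s)\geq a(s)>b$ for $s\in S$. So \eqref{step} does hold for large $j$ in this subsequence, a contradiction.

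By Proposition \ref{well}(4), $m_{\vp_t}(1)\geq t\vol(B)/2$ for large $t$. Given a large integer $N$, take $t=2m_0b^{-N}/\vol(B)$. Induction on $k$, using \eqref{step}, gives
$$m_{\vp_t}(\gamma)\geq m_0\,b^{k-N}\qquad\text{for }\gamma\in S^k,\ 0\leq k\leq N.$$
Hence $\vp_t\leq-1$ on $\gamma B$ for every $\gamma\in S^N$. Proposition \ref{well}(3) now yields
$$(1-e^{-1})\,\frac{|S^N|\vol(B)}{|\Sigma|}\leq\int_M(1-e^{\vp_t})\leq Ct^n=C'b^{-nN},$$
with $C'$ independent of $N$. Thus $\lambda(S)\leq b^{-n}$, and we let $b$ increase to $\min_Sa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
There is a finite set $S$ with $\lambda(S)>1$, so $a(s)<1$ for some $s$. Hence there is a psh function $\psi\leq0$ with $m_\psi(s)<m_\psi(1)$. The function $e^\psi$ is psh, bounded and non-constant.
\end{proof}

Acylindrical hyperbolicity enters only through the next property.

\begin{defn}\label{lps}
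An infinite group $\Gamma$ has \emph{large product sets}, with exponent $\kappa>0$, if there are a non-empty finite set $S_0\subset\Gamma$ and $c>0$ such that $\lambda(S)\geq c|S|^\kappa$ for all finite $S\supset S_0$.
\end{defn}

\begin{lemma}\label{acyl}
A finitely generated acylindrically hyperbolic group has large product sets, with exponent $1/2$.
\end{lemma}

\begin{proof}
By Balasubramanya \cite{Ba}, $\Gamma$ has a non-elementary acylindrical action on a quasi-tree $Y$. For an acylindrical action on a quasi-tree, Kerr \cite[Theorem 1.0.7]{Ke}, building on Delzant--Steenbock \cite{DS}, gives constants $D,c_0>0$ such that every finite $S\subset\Gamma$ satisfies one of the following:
\begin{itemize}
\item[(a)] $S$ generates a virtually cyclic group;
\item[(b)] some point of $Y$ is moved by less than $D$ by every element of $S$;
\item[(c)] $|S^N|\geq(c_0|S|)^{\lfloor(N+1)/2\rfloor}$ for all $N$.
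\end{itemize}
Let $S_0$ consist of generators of $\Gamma$ and a loxodromic element of translation length greater than $D$. For $S\supset S_0$ only (c) is possible, so $\lambda(S)\geq(c_0|S|)^{1/2}$.
\end{proof}

Let $h$ be the upper semicontinuous regularization of
$$\sup\{\psi\mid\psi\text{ psh on }M,\ \psi\leq-\zeta\}.$$
It is psh, and $-1\leq h\leq-\zeta$. In particular $h=-1$ on $B$, and $h<0$ by the maximum principle. Theorem \ref{main}(3) follows from Lemma \ref{acyl} and the first part of the next proposition.

\begin{prop}\label{Lq}\leavevmode
\begin{enumerate}
\item If $\Gamma$ has large product sets with exponent $\kappa$, then $h\in L^q(M)$ for all $q>n/\kappa$.
\item For every $t\geq1$ we have $h\leq\vp_t/t$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Note that $\kappa\leq 1$, since $\lambda(S)\leq|S|$; so $q>1$. Let $0<\eps\leq\min_{S_0}a$. If $S$ is finite and $S_0\subset S\subset\{a\geq\eps\}$, then Theorem \ref{entropy} gives $c|S|^\kappa\leq\eps^{-n}$. Hence
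$$\#\{\gamma\mid a(\gamma)\geq\eps\}\leq C\eps^{-n/\kappa},$$
and $\sum_\gamma a(\gamma)^q<\infty$ for $q>n/\kappa$.

By Lemma \ref{harnack}, there is $C$ such that every psh $\psi\leq0$ with $m_\psi(1)=1$ satisfies $C\psi\leq-1$ on $Q$. Then $C\psi\leq h\leq0$. Taking the infimum over $\psi$ gives $m_h(\gamma)\leq Ca(\gamma)$. Applying Lemma \ref{harnack} to $h\circ\gamma$, we get $\int_{\gamma B}|h|^q\leq C'a(\gamma)^q$. It remains to sum over $\gamma$.

(2) The function $th-\vp_t$ is upper semicontinuous, and its upper limit at infinity is at most $0$ by Proposition \ref{well}(2). If it is positive somewhere, it has a positive maximum at some point $x$. There $\vp_t$, up to a constant, touches the psh function $th$ from above. So $\ddc\vp_t\geq0$ at $x$, and \eqref{MA} gives $\vp_t(x)\geq-t\zeta(x)\geq th(x)$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{gv} and \ref{nv}}\label{apl}

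Let $\alpha\in\Omega^p_{(2)}(M)$ with $p<n$. Since $M$ is complete and K\"ahler, $\alpha$ is harmonic, and hence closed \cite[\S 1]{Gr}. So
$$T_\alpha=i^{p^2}\alpha\wedge\bar\alpha\wedge\omega^{n-p-1}$$
is a smooth closed $(n-1,n-1)$-form. It is positive, because every $(1,0)$-covector $\xi$ satisfies
\begin{equation}\label{pos}
i\,\xi\wedge\bar\xi\wedge T_\alpha=c_{n,p}\,|\xi\wedge\alpha|^2\,\omega^n,\qquad c_{n,p}>0.
\end{equation}
The next lemma holds for any $\Gamma$. It is a variant of the integration by parts used in \cite{Gr,JZ,DW}.

\begin{lemma}\label{stokes}
Let $\psi$ be a psh function with $\sup_\gamma\int_{\gamma B}|d\psi|<\infty$. Then $\partial\psi\wedge\alpha=0$ almost everywhere. This applies to every bounded psh function.
\end{lemma}

\begin{proof}
Let $u=f(\psi)$, where $f(x)=\log(1+e^x)$. Then $u$ is psh and $|du|\leq|d\psi|$. Local regularization and Fatou's lemma give $\ddc u\geq f''(\psi)\,i\partial\psi\wedge\db\psi$ as currents. Since $T_\alpha$ is closed,
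$$0\leq\int_M\rho_R\,\ddc u\wedge T_\alpha=-\int_Mi\partial\rho_R\wedge\db u\wedge T_\alpha\leq C\int_{\supp d\rho_R}|d\psi|\,|\alpha|^2 .$$
The mean value inequality shows that $\sum_\gamma\sup_{\gamma B}|\alpha|^2<\infty$. So $|d\psi|\,|\alpha|^2$ is integrable, and the right side tends to $0$ as $R\to\infty$. Thus the positive measure $\ddc u\wedge T_\alpha$ vanishes. As $f''(\psi)>0$ almost everywhere, \eqref{pos} gives the first assertion. If $\psi$ is bounded, the hypothesis follows by applying Lemma \ref{compact} to the functions $\psi\circ\gamma$.
\end{proof}

\begin{rmk}
Let $\Gamma$ be any infinite group. Then at every point of $M$ there is a covector $\xi\neq0$ such that $\xi\wedge\alpha=0$ for all $L^2$ holomorphic forms $\alpha$ of degree less than $n$. Indeed, the points with this property form an analytic set, which has positive measure by Theorem \ref{linear} and Lemma \ref{stokes}. In degree one this recovers the known fact that any two such forms are proportional; see \cite{NR}.
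\end{rmk}

\begin{assumption}
For the rest of this section, $\Gamma$ has large product sets. By Lemma \ref{acyl}, this covers the situation of Theorems \ref{gv} and \ref{nv}. We fix $q<\infty$ with $h\in L^q(M)$.
\end{assumption}

\begin{prop}\label{cpt}
There are compactly supported Borel functions $0\leq g_1\leq g_2\leq\dots\leq1$, tending to $1$ almost everywhere, such that the currents $g_jT_\alpha$ are closed for all $\alpha\in\Omega^p_{(2)}(M)$, $p<n$.
\end{prop}

\begin{proof}
Put $h_\gamma=h\circ\gamma^{-1}$, so that $h_\gamma=-1$ on $\gamma B$. Choose a smooth function $\vartheta:\bR\to[0,1]$ with $\vartheta(-1)=0$ and $\vartheta=1$ on $[-1/2,\infty)$. Exhaust $\Gamma$ by an increasing sequence of finite sets $F_j$, and define
$$g_j=\prod_{\gamma\notin F_j}\vartheta(h_\gamma).$$
This function vanishes on $\gamma B$ for every $\gamma\notin F_j$, so it is supported in the compact set $F_j\bar B$. Since $h\in L^q(M)$, the sum $\sum_\gamma|h_\gamma|^q$ is locally integrable. Therefore, for almost every $x$, only finitely many $\gamma$ satisfy $h_\gamma(x)<-1/2$, and $g_j(x)=1$ for large $j$.

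By Lemma \ref{stokes} we have $\partial h_\gamma\wedge\alpha=0$, and hence also $\db h_\gamma\wedge\bar\alpha=0$. So $dh_\gamma\wedge T_\alpha=0$ almost everywhere. A finite product $g$ of functions $\vartheta(h_\gamma)$ lies in $W^{1,1}_{\rm loc}$, and the chain rule gives $d(gT_\alpha)=dg\wedge T_\alpha=0$. Finally, $g_j$ is a decreasing limit of such products, so $g_jT_\alpha$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gv}]
Let $\alpha\in\Omega^p_{(2)}(M)$ with $p<r$. The form $\eta$ is exact and $g_jT_\alpha$ is closed with compact support, so $\int_Mg_j\,\eta\wedge T_\alpha=0$. Since $\eta\wedge T_\alpha\geq0$ and $g_j\to1$ almost everywhere, we get $\eta\wedge T_\alpha=0$.

At each point of a non-empty open set we have $\eta\geq\sum_{k=1}^ri\,\xi_k\wedge\bar\xi_k$ for some linearly independent covectors $\xi_k$. By \eqref{pos}, $\xi_k\wedge\alpha=0$ for all $k$, so $\alpha$ is divisible by $\xi_1\wedge\dots\wedge\xi_r$ there. As $p<r$, the form $\alpha$ vanishes on this open set, and thus on $M$.

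The Hodge star operator identifies the $L^2$ harmonic forms of type $(n,k)$ with $\Omega^{n-k}_{(2)}(M)$. So Atiyah's index theorem \cite{At} reads
$$\chi(X,K_X)=\sum_{k=0}^n(-1)^k\dim_\Gamma\Omega^{n-k}_{(2)}(M).$$
If $r=n$, only the term $k=0$ remains.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tower}]
Let $b_j=\sum_i|\alpha_i|^2$, for an orthonormal basis $(\alpha_i)$ of $H^0(X_j,\Omega^p_{X_j})$. This function descends to $X$, and $\int_Xb_j=h^{p,0}(X_j)/[\Gamma:\Gamma_j]$. Its value at a point $x$ is at most $\binom np\sup_{\|\alpha\|=1}|\alpha(x)|^2$, so the $b_j$ are uniformly bounded. Every compact subset of $M$ injects into $X_j$ for large $j$. If $b_j(x)$ did not tend to $0$, Montel's theorem would therefore give a non-zero element of $\Omega^p_{(2)}(M)$. So $\int_Xb_j\to0$ for $p<r$. The last assertion follows from $\chi(X_j,K_{X_j})=[\Gamma:\Gamma_j]\,\chi(X,K_X)$.
\end{proof}

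\begin{proof}[Proof of Theorem \ref{nv}(1)]
Let $\sigma\neq0$ be a bounded holomorphic $n$-form. We cut it off to a set of finite volume, and correct the result by H\"ormander's method.

Put $u=\vp_t/t$. This function is smooth with bounded gradient, $\ddc u\geq-\omega/t$, and $h\leq u\leq0$ by Proposition \ref{Lq}(2). Fix a ball $B'$ which is relatively compact in $B$. By Proposition \ref{well}(1) and (4), $u\to-1$ in $L^1(B)$ as $t\to\infty$. The sub-mean value inequality then gives $u\leq-5/6$ on $B'$ for large $t$.

Choose a smooth function $\theta:\bR\to[0,1]$, equal to $1$ on $(-\infty,-2/3]$ and to $0$ on $[-1/3,\infty)$. Both $\theta(u)\sigma$ and $\theta'(u)\sigma$ vanish outside $\{h\leq-1/3\}$, a set of finite volume. So their $L^2$ norms are bounded independently of $t$. The form
$$f=\db\big(\theta(u)\sigma\big)=\db u\wedge\theta'(u)\sigma$$
is square integrable and $\db$-closed.

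Fix $N>0$, and consider the bounded weight $\Phi=Nu+(1+u)^2$. It satisfies
$$\ddc\Phi\geq i\partial u\wedge\db u-\eps\omega,\qquad\eps=(N+2)/t.$$
In this paragraph, norms and adjoints are taken in $L^2(e^{-\Phi})$. As $M$ is complete, the Bochner--Kodaira--Nakano inequality \cite[Chapter VIII, \S\S3--4]{De2} gives
$$\|(\db u\wedge\,\cdot\,)^*y\|^2\leq\|\db y\|^2+\|\db^*y\|^2+\eps\|y\|^2$$
for all $(n,1)$-forms $y$ in the domains of $\db$ and $\db^*$. Given $y$ in the domain of $\db^*$, apply this to the orthogonal projection of $y$ onto $\ker\db$, which has the same image under $\db^*$ and the same inner product with $f$. We obtain
$$|\langle f,y\rangle|^2\leq\|\theta'(u)\sigma\|^2\,\big(\|\db^*y\|^2+\eps\|y\|^2\big).$$
By the Hahn--Banach theorem, there are forms $v_t$ and $e_t$ with $f=\db v_t+\sqrt\eps\,e_t$ and
\begin{equation}\label{est}
\int_M\big(|v_t|^2+|e_t|^2\big)e^{-\Phi}\leq\int_M|\theta'(u)\sigma|^2e^{-\Phi}\leq Ce^{2N/3}.
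\end{equation}
Here we used that $u\geq-2/3$ wherever $\theta'(u)\neq0$. The constant $C$ depends neither on $t$ nor on $N$.

Let $t\to\infty$ with $N$ fixed. Since $\Phi\leq1$, the forms $\tau_t=\theta(u)\sigma-v_t$ are bounded in the unweighted space $L^2(M)$, and $\db\tau_t=\sqrt\eps\,e_t\to0$. So a subsequence converges weakly to some $\tau\in\Omega^n_{(2)}(M)$. On $B'$ we have $\theta(u)=1$ and $\Phi\leq1-5N/6$ for large $t$. Hence \eqref{est} gives
$$\int_{B'}|\tau-\sigma|^2\leq Ce^{1-N/6}.$$
For large $N$ this is less than $\int_{B'}|\sigma|^2$, and then $\tau\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nv}(2)]
Take $\omega$ in the given class. Then $\omega=d\beta$ on $M$ for a real $1$-form $\beta$. By Theorem \ref{gv} with $\eta=\omega$, and by part (1), it suffices to find a non-zero bounded holomorphic $n$-form. For this we use Gromov's twisting argument.

The cocycle $\gamma\mapsto[\gamma^*\beta-\beta]$ represents the image of $[\omega]$ in the term $H^1(\Gamma,H^1(M,\bR))$ of the Cartan--Leray spectral sequence. This image is zero, because $[\omega]$ comes from $H^2(\Gamma,\bR)$. After subtracting a closed form from $\beta$, we may thus write $\gamma^*\beta-\beta=df_\gamma$ for every $\gamma$.

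For $\delta>0$, let $L_\delta$ be the trivial Hermitian line bundle on $M$ with connection $d-i\delta\beta$. It is a holomorphic line bundle with positive curvature form $\delta\omega$. The holomorphic sections of $K_M\otimes L_\delta$ are the $(n,0)$-forms with
\begin{equation}\label{twist}
\db\sigma=i\delta\,\beta^{0,1}\wedge\sigma .
\end{equation}
The maps $\sigma\mapsto e^{-i\delta f_\gamma}\gamma^*\sigma$ preserve \eqref{twist}, and define an action of a central extension of $\Gamma$ by the circle. In this situation the twisted $L^2$-index theorem \cite[\S\S2.3--2.5]{Gr} gives a non-zero $L^2$ harmonic $(n,k)$-form with values in $L_\delta$, for some $k$, provided that
$$\int_Xe^{\delta[\omega]/2\pi}\,\mathrm{ch}(K_X)\,\mathrm{td}(X)\neq0.$$
The left side is a polynomial in $\delta$ of degree exactly $n$, so the condition holds for all small $\delta>0$. The Bochner--Kodaira--Nakano inequality forces $k=0$. We obtain a non-zero $L^2$ solution $\sigma_\delta$ of \eqref{twist}.

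The interior elliptic estimate near $\bar B$, applied to all translates of $\sigma_\delta$, shows that $|\sigma_\delta|$ tends to $0$ at infinity. After translating and scaling, we may assume that $|\sigma_\delta|\leq1$ on $M$, with equality at a point of $B$. Let $\delta\to0$. By elliptic estimates for \eqref{twist}, a subsequence converges locally uniformly to a holomorphic $n$-form $\sigma$ with $\sup_M|\sigma|=1$.
\end{proof}

\section{Examples}\label{exe}

\begin{ex}
Let $X$ be a compact ball quotient of dimension at least two. Its fundamental group is hyperbolic, so it has an infinite torsion quotient $\Gamma$ with Kazhdan's property (T); see \cite{Ol}. Every finite dimensional representation of $\Gamma$ has finite image, and every isometric action of $\Gamma$ on a Hilbert space has a fixed point. So the constructions of \cite{Ey,EKPR,Mo,KS} give nothing on the corresponding cover $M$. However, $\Gamma$ is not amenable, so it has exponential growth, and $M$ carries a non-constant bounded psh function.
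\end{ex}

\begin{ex}
Let $X$ be a simple abelian surface, and let $M=\bC^2/\Lambda$ be an infinite cyclic cover. The real span of $\Lambda$ contains a complex line. Each translate of this line has dense image in a compact real hypersurface of $M$, because $X$ contains no elliptic curve. By Liouville's theorem, all holomorphic functions on $M$ are constant. So are all bounded psh functions, as they lift to $\bC^2$. Thus one cannot ask for a holomorphic function, or for a bounded one, in Theorem \ref{main}(1).
\end{ex}

\begin{ex}
The K\"ahler hypothesis cannot be dropped. The twistor space of a closed oriented hyperbolic $4$-manifold is a compact complex threefold with hyperbolic fundamental group. Its universal cover is a domain $M\subset\mathbb{CP}^3$ swept out by lines. Given $x\in M$, choose a second point $y$ on such a line through $x$. The nearby lines through $y$ lie in $M$ and fill a neighborhood of $x$. Hence every psh function on $M$ is constant.
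\end{ex}

\begin{ex}
Let $M$ be the unit ball in $\bC^n$, with its invariant metric. The psh function $|z|^2-1$ lies in $L^q(M)$ exactly when $q>n$. By the Hopf lemma, every negative psh function is at most $c(|z|^2-1)$ for some $c>0$. So the bound $2n$ in Theorem \ref{main}(3) cannot be replaced by a number less than $n$.
\end{ex}

\begin{ex}
Let $Y$ be the smooth toroidal compactification of the quotient of a ball of dimension at least two by a sufficiently deep non-uniform lattice. It is aspherical \cite{HS}, and $\pi_1(Y)$ is hyperbolic relative to the fundamental groups of the abelian varieties in the boundary. These lift to closed affine spaces in the universal cover, on each of which $h$ is a negative constant. So the function in Theorem \ref{main}(3) cannot in general tend to $0$ pointwise at infinity. Also, $Y$ is not K\"ahler hyperbolic in the sense of \cite{Gr}.

Now suppose that $Y$ is projective, and let $X\to Y$ be a finite morphism from a smooth projective variety, such that the image $\Gamma$ of $\pi_1(X)$ is non-elementary. Then $\Gamma$ is acylindrically hyperbolic. The pullback of an ample class is ample and comes from $H^2(\Gamma,\bR)$. Theorem \ref{nv}(2) gives $\chi(X,K_X)>0$.
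\end{ex}

\begin{ex}
If $\Gamma_1$ and $\Gamma_2$ have large product sets, then so does $\Gamma_1\times\Gamma_2$. Indeed, one of the two projections of a finite set $S$ has at least $|S|^{1/2}$ elements, and projecting does not increase $\lambda$. Hence Theorems \ref{gv} and \ref{nv} also hold for finite products of acylindrically hyperbolic groups.
\end{ex}

\end{document}
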